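# Tightness and isotopy of contact structures in dimension three are EXPSPACE-hard

Claude

*Autonomous unpublished manuscript*

This article concerns the two basic questions about contact structures on a closed 3-manifold: whether a given structure is tight, and whether two given tight structures are isotopic. On circle bundles, E. Giroux [Gi3] and K. Honda [Ho2] obtained explicit classifications. In particular, Giroux reads tightness near a convex surface from its dividing set, and he classifies the universally tight invariant structures by multicurves. For these structures, Lutz twists along disjoint, pairwise non-isotopic essential vertical tori preserve tightness and satisfy no relation.

On an arbitrary closed manifold, V. Colin, E. Giroux and K. Honda [CGH] proved that all tight structures come from finitely many by Lutz modifications. The classification therefore amounts to knowing which modifications are tight and which are isotopic. Tightness has been characterized by open books [HKM1, Wa], and refinements of the Heegaard Floer contact class have been designed to test it [KMVW]. These tests range over infinitely many open books. We show that no efficient test exists. To my knowledge, no complexity lower bound was previously known for either question.

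In Part 1, we state the results. Lutz twists along disjoint tori can satisfy exactly the relations of any finitely presented commutative monoid (Theorem 1.1). Consequently, tightness and the isotopy problem for tight structures are both EXPSPACE-hard (Theorem 1.2). Unconditionally, then, neither problem lies in P, NP, coNP or PSPACE. Both are already PSPACE-hard on graph manifolds. We reduce these statements to the construction of a contact manifold whose isotopies simulate a reversible machine with counters (Theorem 1.5).

In Part 2, we build the logic of the machine from the contact structures tangent to the fibres studied in [Gi3]. Basic slices serve as tokens. A *junction* lets tokens move freely between its boundary components, and a *gear* trades one token for many. The main point is that a gear can do nothing else (Proposition 2.4).

In Part 3, we build a counter (Proposition 3.2). It is the exterior of three links in an overtwisted 3-torus. Each link alone meets every overtwisted disc, but can be moved out of the way once it receives tokens. Releasing the links in cyclic order creates or removes one Lutz twist. A twisted Floer invariant shows that the count cannot become negative.

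In Part 4, we assemble the pieces and prove that every isotopy of the resulting contact manifold follows a run of the machine.

Several ideas are borrowed. Isotopy discretization is due to Colin [Co], and state traversal and templates to Honda [Ho1, Ho3]. The moves performed by junctions and gears are versions of the known behaviour of stabilizations under connected sum and cabling [EH1, EH2, CEM]. Measuring Lutz twists by divisibility by $t-1$ comes from P. Ghiggini and Honda [GH]. Computing with reversible token moves follows R. Hearn and E. Demaine [HD].

All manifolds are oriented, and all contact structures are positive and cooriented. A *Lutz twist* along a pre-Lagrangian torus is the insertion of one full turn $T^2\times[0,2\pi]$ of the structure $\cos\theta\,dx-\sin\theta\,dy=0$.

## 1. Lutz twists and commutative monoids

### A. How to import Mayr–Meyer

A finite list of pairs $(u,v)\in\mathbf N^m\times\mathbf N^m$ presents a commutative monoid. It is the quotient of $\mathbf N^m$ by the equivalence relation $\equiv$ generated by $w+u\equiv w+v$. Given also a finite, possibly empty, set $\mathcal Z\subset\mathbf N^m$, call $w$ *null* if $w\equiv w'+z$ for some $w'\in\mathbf N^m$ and $z\in\mathcal Z$. Integers are written in unary.

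We encode contact structures as in [CGH, §2]. An *encoding* is a triangulation with Legendrian edges, convex faces and tight tetrahedra, together with the dividing arcs of the faces. It determines the structure up to isotopy. Its size is the number of tetrahedra plus the number of arcs. An instance of the isotopy problem consists of two encodings on one triangulation.

**Theorem 1.1.** *For every presentation and every $\mathcal Z$, there are a closed connected contact 3-manifold $(M,\xi)$ and disjoint pre-Lagrangian tori $T_1,\dots,T_m$ with the following properties. For $w\in\mathbf N^m$, let $\xi_w$ be obtained by $w_c$ Lutz twists along each $T_c$.*

**a)** *The structure $\xi_w$ is overtwisted if and only if $w$ is null.*

**b)** *If $w$ and $w'$ are not null, then $\xi_w$ and $\xi_{w'}$ are isotopic if and only if $w\equiv w'$.*

**c)** *A triangulation of $M$, and an encoding on it of $\xi_w$ for any given $w\in\{0,1\}^m$, can be computed in polynomial time.*

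**Theorem 1.2.** *Consider the problem of deciding whether a contact structure on a closed connected 3-manifold is tight, and the problem of deciding whether two tight structures are isotopic.*

**a)** *Both problems are EXPSPACE-hard under polynomial-time reductions. In particular, neither can be solved in polynomial space.*

**b)** *Both are PSPACE-hard when restricted to graph manifolds.*

Thus neither tightness nor overtwistedness has certificates of polynomial size that can be checked in polynomial time. The following statement shows the phenomenon geometrically.

**Corollary 1.3.** *For every $n$, there is a closed contact 3-manifold with an encoding of size polynomial in $n$, and a pre-Lagrangian torus in it, such that $N$ Lutz twists along this torus give a tight structure if and only if $N<2^{2^n}$.*

*Remark.* We prove only lower bounds. The construction glues pieces along tori and gives no information on hyperbolic manifolds.

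### B. Machines

**Definition 1.4.** A *machine* consists of the following data.

- A Boolean formula in conjunctive normal form. Each clause involves at least two variables and repeats none. The incidence graph of variables and clauses is connected.
- Disjoint triples of variables $(r_{c,0},r_{c,1},r_{c,2})$, called *counters*. For each counter, the formula contains the two clauses saying that its variables are not all false and not all true.
- Optionally, one further variable $x_*$, called the *alarm*.

A *position* is a subset of $\mathbf N$ of the form $\{h\}$ or $\{h,h+1\}$. A *configuration* is a satisfying assignment together with a position $\sigma_c$ for each counter, such that $r_{c,i}$ is true exactly when $\sigma_c$ contains an integer congruent to $i$ modulo 3.

Two configurations are *adjacent* if their assignments differ in one variable and, for each counter, one of the two positions contains the other. A component of the resulting graph is *doomed* if the alarm is true in one of its configurations.

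**Theorem 1.5.** *For every satisfiable machine, there are a closed connected 3-manifold $M$ and a contact structure $\xi_\gamma$ on $M$ for each configuration $\gamma$, with the following properties.*

**a)** *Adjacent configurations give isotopic structures. If the alarm is true in $\gamma$, then $\xi_\gamma$ is overtwisted.*

**b)** *If the component of $\gamma$ is not doomed, then $\xi_\gamma$ is tight, and it is isotopic to $\xi_{\gamma'}$ only if $\gamma'$ lies in that component.*

**c)** *There are disjoint tori $T_c$, pre-Lagrangian for all the $\xi_\gamma$, such that adding 3 to $\sigma_c$ performs a Lutz twist along $T_c$.*

**d)** *A triangulation of $M$, and an encoding on it of any given $\xi_\gamma$ whose positions lie in $\{0,\dots,4\}$, can be computed in polynomial time. If there are no counters, $M$ is a graph manifold.*

Parts 2–4 prove this theorem. We first deduce the other statements from it.

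### C. Programming a presentation

We prove Theorem 1.1. Take one counter for each generator, and an alarm. Under single flips, the six allowed values of a triple form a hexagon. One turn around it in the *forward* direction adds 3 to the position. Starting from $\{3n,3n+1\}$, a *backward* turn is possible if and only if $n\ge1$.

Construct a graph $\mathcal G$ whose vertices $g$ are labelled by values $\rho(g)$ of the counter and alarm variables. Adjacent labels will differ in one variable. At the base vertex, the true variables are the $r_{c,0}$ and the $r_{c,1}$.

- For each relation $(u,v)\neq(0,0)$, attach a cycle at the base vertex. Along it, first each counter $c$ makes $u_c$ backward turns, and then each counter $c$ makes $v_c$ forward turns.
- For each $z\in\mathcal Z$, attach a path. Along it, each counter $c$ makes $z_c$ backward turns, and then $x_*$ becomes true.

Adding a trivial relation if necessary, we may assume that $\mathcal G$ has an edge. It has no cycle of length less than six.

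Introduce a variable $y_g$ for each vertex. Besides the clauses required for counters, impose:

- the clause $\bigvee_g y_g$;
- the clause $\neg y_g\vee\neg y_{g'}$ for each pair of distinct non-adjacent vertices;
- for each $g$ and each counter or alarm variable $x$, the clause saying that $y_g$ is false, or $x$ has its value in $\rho(g)$, or $y_{g'}$ is true for a neighbour $g'$ whose label differs from $\rho(g)$ at $x$.

In a satisfying assignment, the true $y$-variables form a vertex $g$ or an edge $gg'$. The other variables have the values $\rho(g)$ in the first case, and $\rho(g)$ or $\rho(g')$ in the second. The graph of satisfying assignments is therefore $\mathcal G$ with every edge cut into three.

Let $\gamma_w$ be the configuration over the base vertex with positions $\{3w_c,3w_c+1\}$. From a given configuration, a flip can be performed in at most one way. The cycle of a relation can be traversed from $\gamma_w$ exactly when the relation applies to $w$ in that direction, and traversing it applies the relation. The path of $z$ can be traversed exactly when $w-z\in\mathbf N^m$.

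So $\gamma_w$ and $\gamma_{w'}$ are connected if and only if $w\equiv w'$, and the component of $\gamma_w$ is doomed if and only if $w$ is null. The machine has polynomial size, and Theorem 1.5 gives the result. ∎

### D. Lower bounds

*Proof of Theorem 1.2.* a) Given a presentation and two words, deciding whether $w\equiv w'$ is EXPSPACE-hard [MM]. So is deciding whether $w$ is null for $\mathcal Z=\{z\}$; this is the coverability problem [MM, KM]. By adding generators and relations, we may assume that $w$ and $w'$ are generators. Apply Theorem 1.1, with $\mathcal Z=\varnothing$ for isotopy and $\mathcal Z=\{z\}$ for tightness. The class EXPSPACE is closed under complement, and it strictly contains PSPACE by the space hierarchy theorem.

b) It is PSPACE-complete to decide whether two solutions $s,s'$ of a 3-CNF formula are joined by single flips through solutions [GKMP]. Unit and tautological clauses can be eliminated. Add a variable $x_*$, initially false, and the clauses $\neg x_*\vee\ell$ for all literals $\ell$ that are true in $s'$. This gives a machine without counters, and it does not change whether $s$ and $s'$ are connected.

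If $x_*$ is declared to be the alarm, then $\xi_s$ is overtwisted exactly when $s$ and $s'$ are connected. If no alarm is declared, then $\xi_s$ and $\xi_{s'}$ are tight, and they are isotopic exactly when $s$ and $s'$ are connected. ∎

*Proof of Corollary 1.3.* Mayr and Meyer [MM] construct a presentation of size $O(n)$ with generators $S,F,C,B$, among others, which has the following property in multiplicative notation. The words equivalent to $SC$ that contain $S$ or $F$ are exactly $SC$ and $FCB^{e}$, where $e=2^{2^n}$.

Take $\mathcal Z=\{S\}$. Then $FCB^N$ is null for $N\ge e$. If it were null for some $N<e$, multiplying by $B^{e-N}$ would give a word equivalent to $SC$ containing both $S$ and $B$. This is impossible. Apply Theorem 1.1 to $\xi_{FC}$ and the torus of $B$. ∎

## 2. Gears and junctions

### A. How to gear Legendrian fibrations

A *layer* is a contact structure on $T^2\times[0,1]$ with convex boundary. The *slope* of a convex torus is that of its dividing curves. We use the flexibility of convex surfaces [Gi1] freely, together with the following results of [Gi2, Ho1].

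**(C1)** A tight layer contains a boundary-parallel convex torus of every rational slope between its boundary slopes. Either no other slope occurs, and the layer is *minimally twisting*, or all slopes occur.

**(C2)** Suppose that each boundary torus has two dividing curves. Minimally twisting layers between two distinct slopes are classified by signs on the edges of the shortest Farey path, up to permutation within continued fraction blocks. Tight solid tori are classified in the same way, with the path starting at the meridian and its first edge unsigned. These solid tori are distinguished by their Euler number on a meridian disc.

**(C3)** If a tight concatenation of basic slices goes from one slope to a Farey neighbour in less than a half turn, then all its signs agree.

A tight solid torus with two longitudinal dividing curves is called *standard*.

Fix an oriented primitive class $\mu$ on the torus. A *token* is a basic slice between two consecutive Farey neighbours of $\mu$ that does not contain the slope $\mu$. It is positive or negative according as its relative Euler class is dual to $\mu$ or to $-\mu$. The *block* $B(\alpha,\beta)$ consists of $\alpha$ positive and $\beta$ negative tokens, in any order. For a Legendrian knot $\Lambda$ with suitably oriented meridian $\mu$, it is the layer between standard neighbourhoods of $\Lambda$ and of $S_+^\alpha S_-^\beta\Lambda$. We write $S=S_+S_-$.

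Let $A$ be a layer with two dividing curves on each side, whose initial slope is a Farey neighbour of $\mu$. Call $A$ *admissible* if it is tight and the slope $\mu$ does not occur in it, even on its boundary. By (C1)–(C3), for $\alpha,\beta\ge1$,

$$B(\alpha,\beta)\cup A\ \text{ is tight}\iff A\ \text{ is admissible.}\tag{1}$$

Now let $\Sigma$ be a compact connected planar surface with boundary curves $c_j$, and let $f$ be the fibre of $\Sigma\times S^1$. The class $\kappa c_j+nf$ has slope $n/\kappa$. We choose orientations so that slopes decrease as one moves outwards across a boundary torus. A *Legendrian bundle of order $\kappa$* is a contact structure tangent to the fibres, with twisting $-\kappa$ along them. A *copy* of a manifold inside itself is the image of an embedding isotopic to the identity. We need two facts from [Gi3].

**(G1)** A Legendrian bundle of order $\kappa$ has convex boundary tori, with slopes $n_j/\kappa$ satisfying $\sum n_j=-\chi(\Sigma)$. All such integers $n_j$ occur, and they determine the structure up to isotopy. Indeed, these structures correspond to fibred coverings of the unit tangent bundle [Gi3, Proposition 3.3 and Corollary 3.5].

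**(G2)** Suppose that the maximal twisting of Legendrian curves isotopic to the fibre in a contact structure on $\Sigma\times S^1$ is $-\kappa<0$. Then some copy of $\Sigma\times S^1$ is a Legendrian bundle of order $\kappa$. This is [Gi3, Lemma 2.8], whose proof does not use that the base is closed.

**Definition 2.1.** Suppose that $\Sigma$ has at least two boundary components. A *junction* is a Legendrian bundle of order 1 with blocks attached to its boundary tori, where $\mu=f$. Its *stock* is the total number $(\alpha,\beta)$ of positive and negative tokens.

The boundary slopes of a junction are integers with sum $-\chi(\Sigma)-\alpha-\beta$.

**Proposition 2.2.** *A junction is tight. Given any collar of one of its boundary tori, the junction is the union of a Legendrian bundle of order 1 and a single block $B(\alpha,\beta)$ containing this collar, where $(\alpha,\beta)$ is the stock. In particular, the boundary slopes and the stock determine the junction up to isotopy.*

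Fix an integer $p\ge4$ and put $k=16p+1$. Let $\Sigma$ have boundary curves $c_s,c_0,c_1,\dots,c_d$, with $d\ge1$. Form $Q$ by filling $\Sigma\times S^1$ along the torus of $c_s$ with meridian slope $-1/p$. The torus of $c_0$ is the *input*, and the others are the *outputs*. On them, put

$$\mu_0=pc_0+f,\qquad \mu_j=-c_j\quad(1\le j\le d).$$

A vertical annulus from the input to the output $j$, suitably oriented, meets $\mu_0$ algebraically $p$ times and $\mu_j$ once.

**Definition 2.3.** For $\kappa=pn+1>0$, a *gear of order $\kappa$* is the contact structure on $Q$ made of a standard solid torus and the Legendrian bundle of order $\kappa$ with slopes

$$-n/\kappa,\quad n/\kappa,\quad 1/\kappa,\ \dots,\ 1/\kappa .$$

An *enlarged gear* is a gear with a block $B(\alpha,\beta)$ attached to the input and admissible layers $A_1,\dots,A_d$ attached to the outputs. We require that

$$\kappa_0:=\kappa-p(\alpha+\beta)\ge k-3p,$$

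and that the outer slope of $A_1$ be greater than $1/(k+1)$.

The input slope of a gear is $1/p-1/(p\kappa)$, and that of an enlarged gear is $1/p-1/(p\kappa_0)$. The outer slope of each $A_j$ lies in $(0,1/\kappa]$.

**Proposition 2.4.** *Let $Q^+=G\cup B(\alpha,\beta)\cup A_1\cup\dots\cup A_d$ be an enlarged gear.*

**a)** *Every copy of $Q$ in $Q^+$ contains a smaller copy which is a gear.*

**b)** *Let $G'$ be any copy which is a gear. Its complement consists of a block $B(\alpha',\beta')$ and admissible layers $A'_j$, which again present $Q^+$ as an enlarged gear. For each output,*
$$B(p\alpha+1,p\beta+1)\cup A_j\ \cong\ B(p\alpha'+1,p\beta'+1)\cup A'_j\tag{2}$$
*by an isotopy relative to the boundary.*

**c)** *The union $G\cup B(\alpha,\beta)$ is isotopic to the gear of order $\kappa_0$ with $B(p\alpha,p\beta)$ attached to each output.*

### B. Gathering the tokens

We prove Proposition 2.2. Fill each boundary torus with a standard solid torus of meridian $f$. Each of these, together with the adjacent block, is again standard. A Legendrian bundle of order 1 is the unit cotangent bundle of $\Sigma$. The filled manifold is therefore the boundary of the disc cotangent bundle of $\Sigma$ with its corners rounded, that is, the standard tight connected sum of copies of $S^1\times S^2$.

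So the junction is tight. It contains no Legendrian curve isotopic to the fibre with twisting zero, since such a curve would bound an overtwisted disc after filling. (Compare [Ho2, §5].)

The boundary tori other than the chosen one can be ruled by fibres of twisting $-1$. Join them, in the pattern of a tree, by disjoint convex annuli that are isotopic to vertical ones, are bounded by rulings, and avoid the given collar. The dividing set of each annulus consists of two spanning arcs, since otherwise its core could be made Legendrian with twisting zero.

We may therefore rule the annuli by Legendrian fibres. A neighbourhood of these tori and annuli is a Legendrian bundle of order 1. Its complement is a tight layer between integer slopes which contains the collar and avoids the slope $f$. Hence it is a block. The sum of the boundary slopes gives its length $\alpha+\beta$, and the relative Euler number on a section gives $\alpha-\beta$. The last assertion now follows from (G1). ∎

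### C. Rigidity of gears

We prove Proposition 2.4.

**Assertion.** *The manifold $Q^+$ is tight, and no convex torus parallel to its input has slope $\infty$.*

*Proof.* Fill the outputs of $G$ by standard solid tori of meridian slope 0. The Legendrian fibration extends over them, and $G$ becomes a standard solid torus of meridian $\mu_0$. Adding $B(\alpha,\beta)$ and a second standard solid torus of meridian $\mu_0$ gives the tight $S^1\times S^2$.

By (C2), each $A_j$ is a collar of a tight solid torus whose meridian slope lies in $(0,1/\kappa)$: prolong its Farey path by one very short edge. Using these solid tori to fill the outputs instead is a contact surgery with negative coefficients, hence a sequence of Legendrian surgeries [DG1]. So $Q^+$ embeds in a Stein fillable manifold in which $\mu_0$ bounds a meridian disc.

Between the input and a parallel torus of slope $\infty$, there would be a convex torus of slope $1/p$, by (C1). Its Legendrian divides would bound overtwisted discs. ∎

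a) Remove a neighbourhood of the singular fibre from the given copy of $Q$. What remains has negative maximal twisting. Indeed, a Legendrian fibre of twisting zero would lie on a torus parallel to the input, and that torus could be made convex with slope $\infty$.

By (G2), we obtain a Legendrian bundle of some order $\kappa'$, with slopes $n_s/\kappa',n_0/\kappa',\dots,n_d/\kappa'$ satisfying

$$n_s+n_0+n_1+\dots+n_d=d .$$

For the same reason as above, the slope $\infty$ does not occur in the complementary layers or in the complementary solid torus. Hence

$$\frac{n_s}{\kappa'}>-\frac1p,\qquad \frac{n_0}{\kappa'}\ge\frac1p-\frac1{p\kappa_0},\qquad \frac{n_1}{\kappa'}>\frac1{k+1},\qquad n_j\ge1\quad(j\geq1).$$

Put $x=\kappa'+pn_s$ and $y=\kappa'-pn_0$. Then $x\ge1$ and $\kappa'\ge y\kappa_0$. The sum formula becomes

$$y=x+p\sum_{j=1}^d(n_j-1).$$

Since $\kappa_0\ge13p+1\ge\frac34(k+1)$, we also have $n_1>\frac34y$. If $y\ge2$, then $n_1-1>y/4$, so that $y>1+py/4\geq 1+y$. This is absurd.

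Thus $x=y=1$ and $n_j=1$ for all $j\geq 1$. The equality $x=1$ says that the singular solid torus has two longitudinal dividing curves, so it is standard. We have found a gear, of order $\kappa'\ge\kappa_0$.

b) The layers complementary to $G'$ avoid the slope $\infty$, so they are minimally twisting. Their boundary slopes show that the input layer is a block with $\kappa'-p(\alpha'+\beta')=\kappa_0$, and that the output layers are admissible.

Evaluate the relative Euler class of $Q^+$ on a vertical annulus from the input to the output $j$. A gear contributes zero, because the fibre direction is a section of the contact structure along this annulus. A token at the input contributes as much as $p$ tokens of the same sign at the output. The two layers in (2) therefore have the same Euler number on a vertical annulus.

They are both minimally twisting, they both start at the slope $1/(\kappa_0-2)$, and they have the same outer slope. The shortest Farey path from $\infty$ to this outer slope begins with
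$$\infty,\ 1,\ \tfrac12,\ \dots,\ \tfrac1{\kappa_0-2}.$$
Glue the same tight solid torus of meridian $f$ to the inner boundary of both layers. By (C2), the results are tight and have the same Euler number. They thus have the same number of positive signs in each continued fraction block. So do the two layers, which proves (2).

c) The rulings of the outer input torus of $G\cup B(\alpha,\beta)$ have twisting $-\kappa_0$. Applying the argument of a) to this manifold gives a gear whose order is at most $\kappa_0$, hence equal to $\kappa_0$. So $\alpha'=\beta'=0$, and (2) identifies the output layers. ∎

## 3. Counters

### A. How to count with Ghiggini–Honda

Let $R$ be the localization of $\mathbf F_2[t]$ at the ideal $(t-1)$. On $T^3$ we use coordinates $(x,y,\theta)$. Let $P$ be a compact submanifold of $T^3$ with a contact structure having convex boundary. Let $a\in H_2(P)$ act on $R$ by $t^{\int_a dx\wedge dy}$. For submanifolds of $S^3$, use the trivial action.

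There is then a contact class $EH(P)$, defined up to a unit, in the sutured Floer homology $SFH(-P;R)$. If $P$ is closed, one first removes a Darboux ball. We use the following properties [HKM2, HKM3, GH]; see also [JZ] for naturality with twisted coefficients.

- The class of an overtwisted structure is zero.
- Enlarging a manifold by a fixed contact piece induces a linear map that sends contact classes to contact classes, up to units. These maps compose, and an invariant collar induces an isomorphism.
- If $H_2(P)$ acts trivially, then $EH(P)$ is the usual class over $\mathbf F_2$, tensored with $R$.

Define $\nu(P)\in\mathbf N\cup\{\infty\}$ to be the supremum of the $n$ such that $EH(P)$ is divisible by $(t-1)^n$ modulo torsion. It is finite exactly when $EH(P)$ is not torsion, and in that case $P$ is tight. For a Legendrian knot $\Lambda$, write $\nu(\Lambda)$ for the value of $\nu$ on its exterior.

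Fix a torus $T=\{\theta=\theta_0\}$ on which $\cos\theta\,dx-\sin\theta\,dy$ defines a foliation of irrational slope.

**Definition 3.1.** A *leg* is an oriented link with null-homologous components and one distinguished component, together with integers $t_C,r_C$ for each component $C$. Suppose that it is Legendrian for a contact structure with zero Euler class. It has *level* $(a,b)$ if every component satisfies

$$tb(C)=t_C-p(a+b),\qquad rot(C)=r_C+p(a-b).$$

It is *rigid* if its level is $(0,b)$ with $b\le2$. In that case its *test knot* is $S_+S_-^{1+p(2-b)}K$, where $K$ is the distinguished component.

**Proposition 3.2.** *There are disjoint two-component legs $\mathbf L_0,\mathbf L_1,\mathbf L_2\subset T^3\setminus T$ such that the following holds for all large $p$. When $\mathbf L_i$ is rigid with test knot $\Lambda$, define its* height *to be $3\nu(\Lambda)+i$.*

**a)** *Consider any contact structure on $T^3$ with zero Euler class for which $\mathbf L_i$ and $\mathbf L_{i+1}$ are rigid, indices being taken modulo 3. Then the height of $\mathbf L_{i+1}$ is that of $\mathbf L_i$ plus one. In particular, one height is finite if and only if the other is.*

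**b)** *For each position $\sigma$, there is a contact structure with zero Euler class in which, for each $h\in\sigma$, the leg $\mathbf L_h$ has level $(0,0)$ and height $h$, while the remaining legs have level $(1,1)$. The induced structures $\zeta_\sigma$ on the exterior of the three legs satisfy:*

- *if $|h-h'|=1$, attaching $B(p,p)$ to $\zeta_{\{h,h'\}}$ along both components of $\mathbf L_{h'}$ gives a structure isotopic to $\zeta_{\{h\}}$;*
- *the structure $\zeta_{\sigma+3}$ is obtained from $\zeta_\sigma$ by a Lutz twist along $T$.*

Isotopies of exteriors are not required to fix the boundary pointwise.

### B. A knot that survives one stabilization

Let $K\subset S^3$ be the $(2,1)$-cable of the left-handed trefoil. It is fibred, and its open book supports the same overtwisted structure $\xi_{ot}$ as that of the trefoil [BEV]. Its fractional Dehn twist coefficient is $1/2$ [KR], so its monodromy is right-veering. We regard $K$ as the transverse binding. Its exterior is a graph manifold.

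**Lemma 3.3.** *For every Legendrian approximation $\Lambda$ of $K$, the exterior of $S_+\Lambda$ has nonzero contact class over $\mathbf F_2$.*

*Proof.* By [EVZ], a linear map to $HFK^-(-S^3,K)$ sends this class to the Legendrian invariant of $S_+\Lambda$. That invariant is $Ux$, where $x$ is the transverse invariant of $K$ [LOSS]. By [VV] and the grading formula of [OSt], $x$ is the generator in the top Alexander grading $g$.

In a reduced complex, $Ux$ can be a boundary only if there is an arrow of length one to $x$ from Alexander grading $g-1$. By the symmetry of the knot Floer complex, the generator in grading $-g$ would then die in filtration level $1-g$. By [BNS, Theorem 1.3], this happens exactly when the monodromy is not right-veering. ∎

Let $\eta$ be the connected sum of $\xi_{ot}$ with the structure $\cos\theta\,dx-\sin\theta\,dy=0$ on $T^3$, where $\theta\in\mathbf R/2\pi\mathbf Z$. The sum is performed away from $T$. Let $\eta_n$ be obtained from $\eta$ by $n$ Lutz twists very near $T$. These structures have zero Euler class. For every Legendrian approximation $\Lambda$ of $K$,

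$$\nu(S_+\Lambda)=n\quad\text{in }(T^3,\eta_n).\tag{3}$$

To see this, note that $dx\wedge dy$ extends over the Stein filling $T^2\times D^2$ of the standard $T^3$. The twisted cobordism map to $R$ reduces at $t=1$ to the untwisted one, which sends the contact class to 1 [OS]. So the standard $T^3$ has $\nu=0$. Each Lutz twist along $T$ multiplies its class by $t-1$ [GH, Theorem 2]. Now (3) follows from Lemma 3.3 and the connected sum formula.

### C. Completing a link

**Lemma 3.4.** *Let $D\subset(T^3,\eta)$ be a basic slice which is a neighbourhood of $T$, and let $K',K''$ be disjoint transverse knots outside $D$. There is a transverse knot $E$ outside $D$ with the following properties. The link $K'\cup K''\cup E$ is null-homologous. For each of its Legendrian approximations with sufficiently many negative stabilizations on every component, the sutured Floer homology of the exterior over $\mathbf F_2$ has dimension at most one in the $\mathrm{Spin}^c$ structure of $\eta$.*

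*Proof.* Let $N$ be the union of standard neighbourhoods of Legendrian approximations of $K'$ and $K''$. By [HKM2, Theorem 1.1], we can add contact 0- and 1-handles to $D\cup N$ to get a submanifold $W$ whose complement is a standard contact handlebody $F\times[0,1]$. Here $F$ is the positive region of the convex surface $\partial W$. The dividing set $\partial F$ is a transverse link with self-linking number $-\chi(F)$.

These properties are preserved by positive stabilization, that is, by adding to $W$ a 1-handle along an arc of $F$ pushed into the handlebody. We use stabilizations as in [BEV, §3].

One dividing curve $\delta$ of $\partial N$ is transversely isotopic to $K'$. Choose a long subarc of $\delta$ that contains all the feet of 1-handles on $\delta$. Stabilize along an arc in $\partial N$ which is parallel to this subarc, has the same endpoints, and passes around the feet. The complementary short subarc closes up along the new handle to form a component of $\partial F$. This component does not depend on the presence of the other handles. Without them, the stabilization is along a boundary-parallel arc and merely adds a meridian to $\delta$. So the new component is transversely isotopic to $K'$.

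Do the same for $K''$. Then merge all remaining components of $\partial F$ into one knot $E$ by further stabilizations. After a contact isotopy outside $D$, we have $\partial F=K'\cup K''\cup E$.

Take a Legendrian approximation in which every component has negative twisting relative to $F$. Let $\Gamma$ be the sutures of its exterior. Since $tb-rot=-\chi(F)$, the relative Euler number of $\eta$ on $F$ is
$$\chi(F)-\tfrac12|\partial F\cap\Gamma|.$$
This is the value that characterizes outer $\mathrm{Spin}^c$ structures, for the appropriate orientation of $F$ [Ju1, §3].

Decomposing the exterior along $F$ gives $W$. Decomposing $W$ along product discs gives $D$ and balls. By [Ju1, Theorem 1.3] and [Ju2, Proposition 5.4], the outer part of the Floer homology of the exterior is therefore that of $D$. Moreover, differences of $\mathrm{Spin}^c$ structures correspond under the map on $H_1$ induced by inclusion.

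The Floer homology of $D$ has four generators, in four distinct $\mathrm{Spin}^c$ structures [HKM2, §5]. These stay distinct in the exterior, because $H_1(D)$ injects into $H_1(T^3)$. ∎

### D. Moving two links while holding the third

**Lemma 3.5.** *Let $L_0,L_1,L_2$ be disjoint links in a 3-manifold. Let $\phi$ be the end of a compactly supported isotopy, with $\phi(L_0)\cap L_2=\varnothing$. Then $\phi=\phi_2\phi_1\phi_0$, where $\phi_i$ is the end of a compactly supported isotopy that fixes $L_i$.*

*Proof.* Choose the isotopy $\phi^t$ generically, so that $\phi^t(L_0)$ meets $L_2$ only in finitely many crossing changes. We can then move $L_1$ by an isotopy that avoids $\phi^t(L_0)\cup L_2$ at each time $t$. Between crossings, use isotopy extension. Just before a crossing, move $L_1$ off the short arc joining the two strands, and then out of the ball in which the crossing takes place.

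Extend this motion of $L_1$ to an ambient isotopy $\phi_2^t$ fixing $L_2$. The link $(\phi_2^t)^{-1}\phi^t(L_0)$ avoids $L_1$, so its motion extends to an isotopy $\phi_1^t$ fixing $L_1$. Finally put $\phi_0^t=(\phi_2^t\phi_1^t)^{-1}\phi^t$. ∎

**Lemma 3.6.** *In a contact manifold with zero Euler class, let $\Lambda_0,\Lambda_1$ be Legendrian links joined by a smooth isotopy inside an open set. Suppose that corresponding components are null-homologous and have the same $tb$ and $rot$. For all large $p$, the links $S^p\Lambda_0$ and $S^p\Lambda_1$, stabilized on every component, are Legendrian isotopic inside that open set. The Legendrian isotopy can be chosen to induce the same identification of exteriors as the smooth one, up to isotopy.*

*Proof.* Smoothly isotopic Legendrian knots in any contact manifold have a common stabilization [FT, DG2]. Subdivide the smooth isotopy so that, on each time interval, the link stays the core of a fixed tubular neighbourhood. Choose Legendrian approximations at the subdivision times, and apply the cited theorem inside each neighbourhood.

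This joins a stabilization of $\Lambda_0$ to a stabilization of $\Lambda_1$. The classical invariants show that the numbers of stabilizations of each sign agree on each component. Stabilizing further gives the first claim. For the second, all isotopies between two cores that are supported in one tubular neighbourhood induce isotopic maps of exteriors. ∎

### E. Construction of the counter

We prove Proposition 3.2. Choose a thin basic slice $D$ around $T$. Outside it, choose disjoint transverse knots $K_0,K_1,K_2$, each transversely isotopic to $K$ there. Apply Lemma 3.4 to $(K_0,K_1)$ and to $(K_1,K_2)$, obtaining $E_0$ and $E_1$. Put $L_i=K_i\cup E_i$. Here and below, small perturbations make distinct knots disjoint.

Let $\eta'$ be obtained from $\eta$ by a Lutz twist in a collar on one side of $T$, inside $D$. Its Gauss map differs from that of $\eta$ by a loop in $S^2$. So the two plane fields are homotopic relative to the complement of the collar. Both structures are overtwisted on $T^3\setminus T$. By [El1], there is a diffeomorphism $\phi$, the end of an isotopy with compact support in $T^3\setminus T$, such that
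$$\phi^*\eta=\eta'.$$

Apply Lemma 3.4 to $(K_2,\phi K_0)$, with a thinner basic slice. This gives $E_2$ and $L_2=K_2\cup E_2$. All six components are null-homologous.

Replace the $L_i$ by Legendrian approximations, stabilized enough for all three applications of Lemma 3.4. Their classical invariants are the integers $t_C,r_C$, and the $K_i$ are the distinguished components. The link $\phi L_0$ is Legendrian for $\eta$ and has the same classical invariants as $L_0$.

Write $\phi=\phi_2\phi_1\phi_0$ by applying Lemma 3.5 in $T^3\setminus T$, and put

$$\mathbf L=(\mathbf L_0,\mathbf L_1,\mathbf L_2)=(L_0,\ L_1,\ \phi_1^{-1}L_2).$$

We may assume that $\mathbf L_2$ avoids the collar. Indeed, it can be pushed out by a diffeomorphism $\psi$ isotopic to the identity with support in $D\setminus T$, and we can replace $\phi_1,\phi_0$ by $\phi_1\psi^{-1},\psi\phi_0$.

Consider the four links

$$\mathbf L,\qquad \phi_1\mathbf L=(\phi_1L_0,L_1,L_2),\qquad \phi_2\phi_1\mathbf L=(\phi L_0,\phi_2L_1,L_2),\qquad \phi\mathbf L .$$

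Consecutive links in this list are isotopic relative to $L_1$, to $L_2$ and to $\phi L_0$, respectively.

Approximate $\phi_1L_0$, $\phi_2L_1$ and $\mathbf L_2$ by Legendrian links $C_0,C_1,C_2$. Since $tb+rot$ is always odd, we can stabilize so that $C_i$ has the classical invariants of $S^NL_i$, for some common $N$. For $p\ge N$, put

$$\begin{aligned}
\Lambda_{\{0,1\}}&=(L_0,\ L_1,\ S^{p-N}C_2),&\qquad \Lambda_{\{1,2\}}&=(S^{p-N}C_0,\ L_1,\ L_2),\\
\Lambda_{\{2,3\}}&=(\phi L_0,\ S^{p-N}C_1,\ L_2),&\qquad \Lambda_{\{3,4\}}&=\phi\,\Lambda_{\{0,1\}} .
\end{aligned}$$

Identify their exteriors with that of $\mathbf L$ by means of $\mathrm{id}$, $\phi_1$, $\phi_2\phi_1$ and $\phi$.

b) For $h\in\{0,1,2\}$ and $n\ge0$, define $\zeta_{\{3n+h,\,3n+h+1\}}$ to be the restriction of $\eta_n$ to the exterior of $\Lambda_{\{h,h+1\}}$. The same formula holds for $h=3$ up to isotopy, because $\phi^*\eta_n$ is isotopic to $\eta_{n+1}$ away from $\mathbf L$. Define $\zeta_{\{h\}}$ by attaching the blocks $B(p,p)$ to $\zeta_{\{h,h+1\}}$ along $\mathbf L_{h+1}$.

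By (3), in $\eta_n$ the test knots of $K_0,K_1,K_2$ have $\nu=n$, and that of $\phi K_0$ has $\nu=n+1$. This gives the stated heights.

For $h\in\{1,2,3\}$, apply $S^p$ to leg $h-1$ of $\Lambda_{\{h-1,h\}}$ and to leg $h+1$ of $\Lambda_{\{h,h+1\}}$. By Lemma 3.6, for large $p$ the resulting links are Legendrian isotopic in $T^3\setminus T$, relative to leg $h$. These isotopies are compactly supported, so they persist in $\eta_n$. This proves b).

a) Consider the sublink formed by $\mathbf L_i$ and the distinguished component of $\mathbf L_{i+1}$. Stabilize its components negatively to level $(0,2)$. Let $P$ be its exterior, and let $x$ be the contact class of $P$ for the given structure. Let $x_0$ be the class obtained in the same way from the structure of b) with position $\{i,i+1\}$.

The two structures have the same sutures. They have the same relative Euler class, since this is determined by the ambient Euler class and the rotation numbers. As $H_1(P)$ has no torsion, $x$ and $x_0$ lie in the same $\mathrm{Spin}^c$ summand. By Lemma 3.4 and universal coefficients, this summand has rank at most one over $R$.

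The exterior of each of the two test knots is obtained from $P$ by attaching a block $B(1,1)$ and two standard solid tori. Let $\Phi_i$ and $\Phi_{i+1}$ be the corresponding gluing maps. The elements $\Phi_i x_0$ and $\Phi_{i+1}x_0$ are not torsion, so neither is $x_0$.

Hence $x=\lambda x_0$ modulo torsion, for some $\lambda\in\mathbf F_2(t)$. Both values of $\nu$ differ from those of the model by the order of $\lambda$ at $t=1$, which is infinite if $\lambda=0$. The model has heights $i$ and $i+1$, and a) follows. ∎

## 4. Contact manifolds that run machines

### A. How to wire a formula

Fix a Legendrian approximation $\Lambda$ of $K$ in $(S^3,\xi_{ot})$. Its knot type has a Legendrian representative that avoids an overtwisted disc. By Lemma 3.6, the exterior of $S^p\Lambda$ is therefore overtwisted for large $p$. Fix once and for all an integer $p\ge4$ for which this and Proposition 3.2 hold.

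Given a machine, form $M$ from the following pieces.

- For each literal $\ell$, take a manifold $Q_\ell$ as in Part 2, with as many outputs as are needed below.
- For each variable $x$, take a junction with two boundary tori, glued to the inputs of $Q_x$ and $Q_{\neg x}$.
- For each clause, take a junction with one boundary torus for each of its literals $\ell$, glued to an output of $Q_\ell$.
- For each literal $\ell$, take the exterior of an unknot in $S^3$, glued to the first output of $Q_\ell$. This unknot, called the *stop* of $\ell$, is a leg with $(t_C,r_C)=(-1,0)$.
- For each counter $c$, take the exterior of $\mathbf L$ in $T^3$. The two tori of $\mathbf L_i$ are glued to outputs of $Q_{\neg r_{c,i}}$. Let $T_c$ be the copy of $T$ in this piece.
- If there is an alarm, take the exterior of $K$, glued to an output of $Q_{x_*}$. Here $K$ is a leg whose integers are the classical invariants of $\Lambda$.

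From now on $Q$ denotes the union of the $Q_\ell$. Let $Y$ be the disjoint union of the spheres and 3-tori above, and let $Z\subset Y$ be the union of the link exteriors.

**Definition 4.1.** A contact structure on $M$ is *normal*, with parameters $(a_\ell,b_\ell)\in\mathbf N^2$, if the following conditions hold.

- On $Q_\ell$, it is a gear of order $k-p(a_\ell+b_\ell)$.
- The junction of a variable $x$ has stock $(1-a_x-a_{\neg x},\ 2-b_x-b_{\neg x})$.
- The junction of a clause has stock $\big(p(\sum a_\ell-1),\ p\sum b_\ell\big)$, where the sums run over its literals.
- Filling $Z$ with standard solid tori gives a contact structure on $Y$ with zero Euler class, in which each leg attached to $Q_\ell$ has level $(a_\ell,b_\ell)$.

We choose the gluing maps to send $\mu$ to $\mu$ and to match the dividing slopes for one set of parameters. They then match for all parameters. Indeed, increasing $a_\ell+b_\ell$ by one shifts the input slope of $Q_\ell$ by one token and each output slope by $p$ tokens, as seen from either side.

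For a configuration $\gamma$, define $\xi_\gamma$ to be the following normal structure. Its parameters are $(1,1)$ for true literals and $(0,0)$ for false ones. On the counters, use the structures $\zeta_{\sigma_c}$. On the stops and the alarm, use the exteriors of the Legendrian unknot with $tb=-1$ in the tight sphere and of $\Lambda$, stabilized to the required level. This definition gives Theorem 1.5 c).

### B. Running the machine

We prove Theorem 1.5 a).

**Lemma 4.2.** *Suppose that a normal structure has the same parameters as $\xi_\gamma$, and that the two have isotopic restrictions to $Z$. Then it is isotopic to $\xi_\gamma$.*

*Proof.* By (G1) and Proposition 2.2, the two structures are isotopic on every piece. These isotopies may move the boundaries. So, up to isotopy, the structures differ by Dehn twists along the components of $\partial Q$.

The junction of each variable holds one negative token. By Proposition 2.4 c), either adjacent gear can turn it into blocks at its outputs. Each component of $\partial Q$ is therefore parallel to a basic slice, and hence to a $T^2$-invariant layer. On such a layer, a Dehn twist changes $\cos\theta\,dx-\sin\theta\,dy$ by a compactly supported term $g(\theta)\,d\theta$. The linear interpolation consists of contact forms, and Gray's theorem applies. ∎

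Suppose that passing from $\gamma$ to an adjacent configuration $\gamma'$ makes the literal $\ell$ false. Beyond each output of $Q_\ell$ there is a block $B(p,p)$.

- For the stop and the alarm, this holds by definition.
- For a counter, it follows from Proposition 3.2 b).
- For a clause, some other literal of the clause is true, so Proposition 2.2 provides the block.

Apply Proposition 2.4 c) backwards to exchange these blocks for $B(1,1)$ at the input. Move this block across the junction of the variable, and apply Proposition 2.4 c) to $Q_{\neg\ell}$. The result has the parameters of $\xi_{\gamma'}$ and, up to isotopy, the same restriction to $Z$. By Lemma 4.2, it is isotopic to $\xi_{\gamma'}$.

If the alarm is true, then $\xi_\gamma$ contains the exterior of $S^p\Lambda$, which is overtwisted. ∎

### C. Tori with many dividing curves

An isotopy may bring the boundary of a gear onto a torus with many dividing curves. The next lemma allows us to apply Proposition 2.4 in that situation. A *template* for a convex torus is a layer attached to it whose far boundary has the same slope and two dividing curves.

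**Lemma 4.3.** *Let $X$ and $X'$ be layers with the same boundary conditions, with two dividing curves on the inner torus and $2n$ essential ones on the outer torus. Use coefficients in $\mathbf F_2$.*

**a)** *If $EH(X)\ne0$, then $X\cup\tau$ is tight for some template $\tau$.*

**b)** *Suppose that, for every template $\tau$, the layers $X\cup\tau$ and $X'\cup\tau$ are isotopic relative to the boundary or are both overtwisted. Then $EH(X)=EH(X')$.*

*Proof.* Let $H_n$ be the sutured Floer homology for these boundary conditions. It suffices to show that the gluing maps of the templates are jointly injective on $H_n$. We argue by induction on $n$, the case $n=1$ being trivial. Adding two parallel sutures doubles the dimension [Ju2, §9], so $\dim H_n=2\dim H_{n-1}$.

Consider $S^1$-invariant layers over an annulus whose dividing set consists of spanning arcs and one boundary-parallel arc. Using two adjacent locations for that arc, and either end of the annulus, we get maps
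$$u_1,u_2:H_{n-1}\to H_n,\qquad v_1,v_2:H_n\to H_{n-1}.$$

For $i\ne j$, the composite $v_iu_j$ comes from an invariant collar, so it is an isomorphism. For $i=j$, the dividing set has a contractible component, so the layer is overtwisted by Giroux's criterion [Gi3, Theorem 4.5]. Its gluing map is zero, because it factors through tensoring with the class of an overtwisted ball.

Thus $(v_1,v_2):H_n\to H_{n-1}^2$ is onto. By the dimension count, it is injective. ∎

### D. Moving one gear

For a normal structure, declare a variable $x$ true if $a_{\neg x}=0$. Stocks are nonnegative. So every clause has a literal with $a_\ell=1$, and that literal is true. We thus obtain a satisfying assignment. The leg $\mathbf L_i$ of a counter is rigid exactly when $r_{c,i}$ is true.

**Definition 4.4.** The *test manifolds* of a normal structure are the spheres containing the stops, and the exteriors of the test knots of the rigid counter and alarm legs. The structure is *safe* if $\nu$ is finite on all of them.

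In a safe structure, each counter has one or two rigid legs. By Proposition 3.2 a), their heights form a position. So a safe structure determines a configuration. By Lemma 3.3 and Proposition 3.2 b), $\xi_\gamma$ is safe and determines $\gamma$.

Fix disjoint regular neighbourhoods $Q_\ell^\sharp$ of the $Q_\ell$, and let $Q^\sharp$ be their union.

**Proposition 4.5.** *Let $\xi$ be a safe structure in which the alarm, if present, is false. Let $u$ be the end of an isotopy supported in $Q_\ell^\sharp$.*

**a)** *The submanifold $u(Q_\ell)$ contains a copy of $Q_\ell$ which is a gear.*

**b)** *If $u^*\xi$ is a gear on $Q_\ell$, then $u^*\xi$ is normal and safe. Its configuration is equal or adjacent to that of $\xi$.*

*Proof.* Write $(a,b)=(a_\ell,b_\ell)$. Let $(\alpha,\beta)$ be the stock of the junction at the input of $Q_\ell$.

*Step 1: enlarging the gear.* By Proposition 2.2, gather the tokens of each adjacent junction into a block containing its intersection with $Q_\ell^\sharp$. In $Z$, choose collars with convex boundary that contain $Z\cap Q_\ell^\sharp$. This gives

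$$Q^+=Q_\ell\cup B(\alpha,\beta)\cup A_1\cup\dots\cup A_d\ \supset\ Q^\sharp_\ell .$$

Here $\kappa_0=k-p(a+b+\alpha+\beta)\ge k-3p$.

For each output attached to $Z$, put
$$X_j=B(p\alpha+1,p\beta+1)\cup A_j\subset Y,$$
where the block lies in the standard neighbourhood of the corresponding link component. We claim that each $X_j$ lies in a test manifold.

This is clear for the stop. It is also clear for a counter leg when another leg of that counter is rigid, since the test manifold of the latter leg contains $X_j$.

There remain the case of the only rigid leg of a counter and the case of the alarm. In both cases $a_{\neg\ell}=1$. This follows from the clause $r_{c,0}\vee r_{c,1}\vee r_{c,2}$ in the first case and from our hypothesis in the second. Hence $a=\alpha=0$. Since also $\beta\le2-b$, the test manifold of this leg itself contains $X_j$. The claim is proved.

It follows that $EH(X_j)\ne0$. The tori of $X_j$ bound in $Y$, so the coefficients are untwisted there. By Lemma 4.3 a) and (1), there are templates $\tau_j$ for which the layers $A_j\cup\tau_j$ are admissible.

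The outer slope of $A_1$ is greater than $1/(k+1)$. Otherwise, $A_1$ would contain a convex torus of that slope. Its Legendrian divides would be unknots with $tb=0$ in the tight sphere of the stop.

Thus $Q^+$, with the templates attached abstractly, is an enlarged gear. Proposition 2.4 a) gives a).

*Step 2: comparing the layers.* Suppose now that $u(Q_\ell)$ is a gear. By Proposition 2.4 b), its complement in $Q^+$ consists of a block $B(\alpha',\beta')$ and layers $A'_j$. Put

$$a'=a+\alpha-\alpha',\qquad b'=b+\beta-\beta' .$$

The new gear has order $k-p(a'+b')$. By (2), the stock of each adjacent clause changes by $p(a'-a,\,b'-b)$. The junctions therefore have the stocks required in Definition 4.1.

For an output attached to $Z$, put $X'_j=B(p\alpha'+1,p\beta'+1)\cup A'_j$. Replace $\tau_j$ by any other template $\tau$, keeping the other templates fixed. If one of $X_j\cup\tau$ and $X'_j\cup\tau$ is tight, then by (1) we again have an enlarged gear, around the old or the new gear respectively. Then (2) shows that these two layers are isotopic. Lemma 4.3 b) gives

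$$EH(X_j)=EH(X'_j).\tag{4}$$

Since $X_j\cup\tau_j\cong X'_j\cup\tau_j$, the layers $X_j$ and $X'_j$ also have the same relative Euler class.

*Step 3: the new structure.* The new contact structure on $Y$ is obtained by replacing each $X_j$ with $X'_j$. Its Euler class is therefore still zero. The legs attached to $Q_\ell$ now have level $(a',b')$, and the other legs keep their levels. By (4) and the gluing maps, the replacement does not change $\nu$ for any test manifold that contains the relevant $X_j$.

In particular, the sphere of the stop remains tight. Bennequin's inequality $tb+|rot|\le-1$ for the stop [El2] reads $|a'-b'|\le a'+b'$. So $a',b'\ge0$, and $u^*\xi$ is normal.

Suppose that $Q_\ell$ is attached to a counter leg and that another leg of this counter is rigid. Every such other leg keeps its height. If the leg of $Q_\ell$ is rigid before or after the move, Proposition 3.2 a) determines its height from theirs, and that height is finite.

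Suppose instead that $Q_\ell$ is attached to the only rigid leg of a counter, or to the alarm. Then $a=\alpha=0$, so $a'=-\alpha'\le0$ and hence $a'=0$. Since $b+\beta=b'+\beta'$, the replacement turns the old test manifold of this leg into the new one. Its value of $\nu$ is unchanged.

All other test manifolds are unaffected. So $u^*\xi$ is safe, at most one variable has changed, and every leg that stays rigid keeps its height. This proves b). ∎

### E. Following an isotopy

We prove Theorem 1.5 b). Assume that the component of $\gamma$ is not doomed. Call a diffeomorphism *local* if it is the end of an isotopy supported in $Q^\sharp$.

**Lemma 4.6.** *For every diffeomorphism $g$ of $M$ isotopic to the identity, there is a local diffeomorphism $u$ with $u(Q)\subset Q$ such that $(gu)^*\xi_\gamma$ is safe and its configuration lies in the component of $\gamma$.*

*Proof.* The statement holds for the identity. It suffices to pass from $g$ to $g'$ when $g^{-1}g'$ is $C^1$-close to the identity. By isotopy extension, we can write $g'=gvw$, where $v$ is local and $w$ is isotopic to the identity relative to a neighbourhood of $Q$.

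Let $u$ work for $g$. Apply Proposition 4.5 to $(gu)^*\xi_\gamma$ and the copy $u^{-1}v(Q)$, one gear at a time. The configuration stays in the component of $\gamma$, so the alarm stays false and the proposition applies at each step. We obtain a local $u'$ with $u'(Q)\subset u^{-1}v(Q)$ such that $(guu')^*\xi_\gamma$ is safe, with configuration in that component.

Put $u''=v^{-1}uu'$. It is local, and $u''(Q)\subset Q$. Moreover,
$$g'u''=(guu')\,(u''^{-1}wu''),$$
and the last factor is isotopic to the identity relative to $Q$. It affects neither safety nor the configuration. So $u''$ works for $g'$. ∎

Suppose that $\xi_\gamma$ has an overtwisted disc. The disc can be shrunk into a small ball, so some $g$ isotopic to the identity moves $Q$ off it. By Lemma 4.6, there is then a safe structure, with false alarm, that has an overtwisted disc disjoint from $Q$.

Such a disc lies in a junction or in a component of $Z$. Junctions are tight. Each component of $Z$ lies in a test manifold, so it is tight as well. This contradiction shows that $\xi_\gamma$ is tight.

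Now suppose that $g^*\xi_\gamma=\xi_{\gamma'}$ with $g$ isotopic to the identity. Then $\xi_{\gamma'}$ is tight, so the component of $\gamma'$ is not doomed, by Section B.

Lemma 4.6 gives a local $u$ such that $u^*\xi_{\gamma'}$ is safe, with configuration in the component of $\gamma$. On the other hand, we can apply Proposition 4.5 b) to $\xi_{\gamma'}$, one gear at a time. It shows that the same configuration lies in the component of $\gamma'$. The two components therefore coincide. ∎

### F. Size of the construction

It remains to prove Theorem 1.5 d). Without counters, all the pieces are Seifert manifolds or copies of the exterior of $K$. So $M$ is a graph manifold.

The integers $p$ and $k$, the link $\mathbf L$ and the structures $\zeta_\sigma$ do not depend on the machine. Cut the gears and junctions along vertical tori into chains of pieces whose bases have at most three boundary components. In each clause, place the tokens next to the true literals: put $B(0,p)$ at the first and $B(p,p)$ at each of the others.

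The number of pieces is linear in the length of the formula. Only finitely many smooth pieces and gluing maps occur, over all machines. When the positions lie in $\{0,\dots,4\}$, only finitely many contact structures occur on each piece.

Fix triangulations of these finitely many pieces that are compatible with the gluing maps. For each of the contact structures, fix an encoding on the corresponding triangulation, choosing it first on the boundary tori and then extending it to the interior [CGH, §2]. These choices form a finite table that is independent of the input. Copying entries of the table according to the formula and the configuration produces the triangulation of $M$ and the encoding of $\xi_\gamma$ in polynomial time. ∎
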